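\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
{\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\cc}{\mathsf{c}}
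\newcommand{\wt}{\operatorname{wt}}

\title{The Airy line ensemble at the arctic curve of the six-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the six-vertex model with domain wall boundary conditions and weights $a,b,c$ such that $\Delta<1$ and $a\le c$. We show that the frozen corners of weight $a$ are bounded by the curve conjectured by Colomo and Pronko, and that at every interior point of these arcs the outermost paths converge to the Airy line ensemble. When $\max(a,b)\le c$, and in particular for all $\Delta\le 0$, this covers all four arcs of the arctic curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

\subsection{Arctic curves}
A Gibbs measure with hard constraints can feel its boundary conditions at macroscopic distances. A basic example is the \emph{six-vertex model with domain wall boundary conditions} \cite{Kor}. Take the square of vertices $(m,n)$ with $0\le m,n\le N-1$, where $m$ counts rows from the top and $n$ counts columns from the left. A configuration consists of $N$ lattice paths that take unit steps up and to the right. The $k$-th path enters from below in column $k-1$ and leaves to the right in row $k-1$. Paths may not cross or share an edge, but two of them may touch at a vertex where both turn. We call such a vertex a \emph{contact}.

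Fix $a,b,c>0$. A vertex has weight $a$ if it is empty or is a contact, weight $b$ if a single path goes straight through it, and weight $c$ if a single path turns at it. The probability of a configuration is proportional to the product of its vertex weights. The phase of the model is governed by
$$\Delta=\frac{a^2+b^2-c^2}{2ab}.$$
For $\Delta=0$ the model is determinantal and is equivalent to domino tilings of the Aztec diamond. For $a=b=c$ it is the uniform measure on alternating sign matrices.

To view a configuration as a line ensemble, we give the vertex $(m,n)$ the \emph{time} $n-m$ and the \emph{height} $-(m+n)$. We prolong each path by a vertical ray at its start and a horizontal ray at its end. The paths are then graphs of piecewise linear functions with slopes $\pm1$,
$$-|\tau|\ \ge\ L_1(\tau)\ \ge\ L_2(\tau)\ \ge\ \cdots\ \ge\ L_N(\tau),\qquad \tau\in\R .$$
The region above $L_1$ is the top left corner of the square. It is empty, or \emph{frozen}. When $\Delta<1$, simulations show four macroscopic frozen corners, whose boundaries form the \emph{arctic curve}. This leads to the following question.

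\smallskip
\emph{Where is the arctic curve, and are its fluctuations the same as in the determinantal case?}
\smallskip

Colomo and Pronko \cite{CP10}, together with Zinn-Justin \cite{CPZ} when $\Delta<-1$, predicted an explicit curve, which we recall in Section \ref{S2.1}. Its fluctuations are expected to be those of the KPZ universality class; see \cite{LKV} for numerical evidence. Our main result confirms both predictions when $a\le c$. We write $\CA=\{\CA_k\}_{k\ge1}$ for the stationary Airy line ensemble \cite{CH}.

\begin{theorem}\label{Thm1}
Suppose that $\Delta<1$ and $a\le c$. Let $\sh$ be the function whose graph over $(\tau_-,\tau_+)$ is the Colomo--Pronko arc of Definition \ref{DefArc}, and which equals $-|\tau|$ elsewhere. Then $\sup_\tau|N^{-1}L_1(\tau N)-\sh(\tau)|\to0$ in probability as $N\to\infty$. Moreover, for every $\tau\in(\tau_-,\tau_+)$ there are explicit constants $\cc_1,\cc_2>0$ such that
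$$\frac{L_k(\tau N+\cc_2N^{2/3}x)-\sh(\tau)N-\sh'(\tau)\,\cc_2N^{2/3}x}{\cc_1N^{1/3}}\ \Longrightarrow\ \CA_k(x)-x^2,$$
jointly in $k\in\N$ and uniformly for $x$ in compact sets.
\end{theorem}

\begin{remark}
Reflecting the square in a horizontal or vertical axis preserves the model up to exchanging $a$ and $b$. The theorem therefore describes two opposite arcs if $a\le c$, and the other two if $b\le c$. All four arcs are covered when $\max(a,b)\le c$. This includes every $\Delta\le0$, and hence the whole antiferroelectric phase. We do not assume $b\le c$, so the model need not be monotone, and every value $\Delta<1$ occurs.
\end{remark}

\begin{remark}
The condition $a\le c$ says that contacts are not rewarded. It is used in (\ref{Wbound}) and Lemma \ref{LemSwap}. We do not treat the top left corner when $a>c$, nor the inner phase boundary that appears when $\Delta<-1$.
\end{remark}

The theorem is restated with its constants as Theorem \ref{ThmMain} and Corollary \ref{Cor}. Its proof uses no formula for the distribution of $L_1$ near the arctic curve. Instead, we probe $L_1$ with one additional path. Adding a row and a column with adjustable weights creates such a path, and the Izergin--Korepin determinant computes its partition function. In the scaling limit the extra path becomes an independent Brownian motion $\CX$, with slope $-2z_1$ to the left of the origin and $-2z_2$ to the right. The computation then says that the rescaled top path $f$ satisfies
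\begin{equation}\label{Rains0}
\E\exp\Big((z_1-z_2)\sup_{x}\big(f(x)-\CX(x)\big)\Big)=\exp\Big(\frac{z_1^3-z_2^3}{3}\Big).
\end{equation}
For $z_1>z_2$ this bounds $f$ from above, and for $z_1<z_2$ it bounds $f$ from below. Together, the two bounds locate the top path to within $O(N^{1/3})$. We then exchange pieces of the paths with pieces of independent random walks. This replaces monotone couplings, and shows that the whole ensemble is tight with Brownian Gibbsian limits. The theorem of Aggarwal and Huang \cite{AH} identifies each limit up to a random affine shift, and (\ref{Rains0}) forces the shift to vanish.

We close with a discussion of earlier work. For $\Delta=0$ the arctic circle was found by Jockusch, Propp and Shor \cite{JPS}, and the Airy process by Johansson \cite{J05}. For $a=b=c$, Aggarwal \cite{Agg} established the arctic curve, and Ayyer, Chhita and Johansson \cite{ACJ} found the limiting law of the maximum of $L_1$. Very recently Liao \cite{Liao} obtained the Airy line ensemble at that point. As far as we know, neither the curve nor its fluctuations had been established for general weights. The points where the curve touches the sides of the square behave differently and were studied by Gorin and Liechty \cite{GL}. For the stochastic six-vertex model, where $\Delta>1$, see \cite{ACH}.

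Our starting point is the paper of Dimitrov and Matetski \cite{DM}. They showed that a Brownian Gibbsian line ensemble is determined by its top curve. They also proposed to prove convergence of non-determinantal models in three stages: find the limit of the top curve, prove tightness and the Gibbs property, and apply a characterization theorem. The result of \cite{AH} greatly reduces the information needed in the first stage, and in this paper all of that information comes from (\ref{Rains0}).

Several ingredients have precedents. Using one displaced path to locate the arctic curve is the idea of the tangent method of Colomo and Sportiello \cite{CS}, made rigorous for $a=b=c$ in \cite{Agg}. Boundary correlations were expressed through orthogonal polynomials in \cite{CP05}, and asymptotics of the Izergin--Korepin determinant with a few perturbed parameters appear in \cite{GL}. In last passage percolation, identities of the form (\ref{Rains0}) go back to Rains \cite{Rains}, and they were turned into tail bounds by Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. Our exchange argument is a relative of the cluster swaps in \cite{She}, and the density bound it gives is in the spirit of \cite{Dau}. The use of curvature to control lower curves follows \cite{CHK}.

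\subsection{Outline of the paper}
Section \ref{S2} defines the arctic curve, states the main result and formulates the lemmas on which it rests. In Section \ref{S3} we establish (\ref{Rains0}), derive its consequences and develop the exchange argument. Section \ref{S4} proves the main result. The computations behind the lemmas of Section \ref{S2} are collected in Section \ref{S5}.

\section{Definitions, main result and basic lemmas}\label{S2}

\subsection{Line ensembles and the arctic curve}\label{S2.1}
A \emph{line ensemble} is a random element $\CL=\{\CL_k\}_{k\ge1}$ of $C(\N\times\R)$, with the topology of uniform convergence on compact sets. We call it \emph{Brownian Gibbsian} if $2^{-1/2}\CL$ has the Brownian Gibbs property of \cite[Definition 2.5]{DM}. Thus the curves are strictly ordered and, given everything else, finitely many consecutive curves on an interval are Brownian bridges with diffusion parameter $2$, conditioned to avoid each other and their neighbors. We use the following characterization.

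\begin{proposition}[\cite{AH}]\label{PropAH}
Let $\CL$ be a Brownian Gibbsian line ensemble such that the family $\{\CL_1(x)+x^2\}_{x\in\R}$ is tight. Then $\CL$ has the law of $\{\CA_k(x)-x^2+2\xi x+\zeta\}$ for some random vector $(\xi,\zeta)$ independent of $\CA$.
\end{proposition}

Write $[u]=\sin u$ if $|\Delta|<1$, $[u]=u$ if $\Delta=-1$, and $[u]=\sinh u$ if $\Delta<-1$. After multiplying the weights by a common constant, we have
$$a=[\gamma-t],\qquad b=[\gamma+t],\qquad c=[2\gamma],\qquad |t|<\gamma,$$
where $\gamma<\pi/2$ in the first case and $\gamma=1$ in the second. Put $\alpha=\pi/(2\gamma)$ and
$$\vartheta(u)=\frac{\sin\alpha u}{\alpha},\ \ \Theta(u)=1\quad(\Delta\ge-1),\qquad\quad \vartheta(u)=\frac{\theta_1(\alpha u)}{\alpha\theta_1'(0)},\ \ \Theta(u)=\theta_4(\alpha u)\quad(\Delta<-1),$$
where $\theta_1,\theta_4$ are the Jacobi theta functions with nome $e^{-\pi\alpha}$. Then $\vartheta(u)=\vartheta(2\gamma-u)>0$ on $(0,2\gamma)$, and $\Theta$ is positive and $2\gamma$-periodic on $\R$. Define
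$$\varphi(s)=\frac{[2\gamma]}{[\gamma-s][\gamma+s]},\qquad g(u)=\frac{d}{du}\log\frac{[u]}{\vartheta(u)}.$$
For $s\in(t,\gamma)$ let $\bar s=\gamma+t-s$, which also lies in $(t,\gamma)$, and set
\begin{equation}\label{DefD}
\begin{gathered}
D(s;m,n)=m\,\varphi(s)+n\,\varphi(\bar s)-g(\gamma-s)-g(s-t),\\
\varrho(s)=\frac{\varphi(s)+\varphi(\bar s)}2,\qquad p(s)=\frac{\varphi(\bar s)-\varphi(s)}{\varphi(\bar s)+\varphi(s)},\qquad \sigma^2(s)=-\frac{p'(s)}{\varrho(s)}.
\end{gathered}
\end{equation}

\begin{lemma}\label{LemArc}
For each $s\in(t,\gamma)$, the equations $D=\partial_sD=0$ have a unique solution $(m,n)=(\sm(s),\sn(s))$. It lies in $(0,1)^2$, and $\partial_s^2D>0$ there. Furthermore, $\sm'<0<\sn'$, $p'<0$, $\sm(\gamma-)=\sn(t+)=0$, and $g>0$ on $(0,2\gamma)$. In the coordinates of time and height, the curve $s\mapsto(\sm(s),\sn(s))$ has slope $p(s)$.
\end{lemma}

\begin{definition}\label{DefArc}
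The \emph{Colomo--Pronko arc} is the curve $(\sm(s),\sn(s))$, $s\in(t,\gamma)$, that is, the envelope of the lines $D(s;\cdot,\cdot)=0$. We let $(\tau_-,\tau_+)$ be the range of $\sn-\sm$, and put $\sh(\sn-\sm)=-(\sm+\sn)$.
\end{definition}

\subsection{Main result}
From now on we assume that $\Delta<1$ and $a\le c$, and we fix $s\in(t,\gamma)$. The functions $\sm,\sn,\varrho,p,\sigma$ are evaluated at $s$ unless another argument is shown. Let
\begin{equation}\label{Consts}
\cc_1=\frac1\varrho\Big(\frac12\,\partial_s^2D(s;\sm,\sn)\Big)^{1/3},\qquad \cc_2=\frac{2\cc_1^2}{\sigma^2}.
\end{equation}
The \emph{rescaling} of a path $X$, viewed as a function of time, is
$$x\ \mapsto\ \frac{X\big((\sn-\sm)N+\cc_2N^{2/3}x\big)+(\sm+\sn)N-p\,\cc_2N^{2/3}x}{\cc_1N^{1/3}}.$$
Let $\CL^N_k$ be the rescaling of $L_k$, with $\CL^N_k=\CL^N_N$ for $k>N$.

\begin{theorem}\label{ThmMain}
As $N\to\infty$, the line ensembles $\CL^N$ converge weakly to $\{\CA_k(x)-x^2\}$.
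\end{theorem}

Let $F_1$ and $F_2$ be the GOE and GUE Tracy--Widom distribution functions.

\begin{corollary}\label{Cor}
The following statements hold as $N\to\infty$.
\begin{enumerate}
\item $\sup_\tau|N^{-1}L_1(\tau N)-\sh(\tau)|\to0$ in probability.
\item Let $(m_N,n_N)=N(\sm,\sn)-\frac12\cc_1rN^{1/3}(1,1)+o(N^{1/3})$. The probability that all vertices $(m,n)$ with $m\le m_N$ and $n\le n_N$ are empty tends to $F_2(r)$.
\item If $s=(\gamma+t)/2$, then $\PP\big(\max_\tau L_1(\tau)\le-(\sm+\sn)N+\cc_1rN^{1/3}\big)\to F_1(4^{1/3}r)$.
\end{enumerate}
\end{corollary}

\begin{remark}
Take $t=0$ and $s=\gamma/2$. For $\gamma=\pi/4$ formula (\ref{Consts}) gives $\cc_1=2^{-5/6}$ and $\cc_2=2^{-1/6}$, which are the constants for the Aztec diamond in \cite{J05}. For $\gamma=\pi/3$, that is $a=b=c$, we get $\sm=\sn=1-\sqrt3/2$ and $\cc_1=2^{-1/3}3^{-1/6}$.
\end{remark}

\subsection{Basic lemmas}
For consecutive edges $e,e'$ of a path, let $\wt(e,e')$ be $b/a$ if they are parallel and $c/a$ otherwise. The weight $\wt(X)$ of a finite path is the product of these factors. Dividing all vertex weights by $a$, we see that the probability of a configuration is proportional to
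\begin{equation}\label{Law}
\kappa^{\#\{\text{contacts}\}}\prod_{k=1}^N\wt(L_k),\qquad \kappa=a^2/c^2\le1,
\end{equation}
where only vertices of the square contribute. For $u\in(t,\gamma)$ put
\begin{equation}\label{xyw}
\sw(u)=\frac{[u-t]}{[\gamma-u]},\qquad \sx(u)=\frac{[\gamma-u]}{[\gamma+u]}=\frac a{b+c\sw(u)},\qquad \sy(u)=\sx(\bar u)=\frac a{b+c/\sw(u)}.
\end{equation}
The equalities follow from the addition formula for $[\,\cdot\,]$. The function $\sw$ is strictly increasing, and
\begin{equation}\label{logder}
(\log\sx)'(u)=-\varphi(u),\qquad(\log\sy)'(u)=\varphi(\bar u).
\end{equation}

The \emph{free walk with parameter $u$} is the up-right path whose steps form a Markov chain that turns with probability $c\sw/(b+c\sw)$ after a step up and with probability $c/(b\sw+c)$ after a step to the right, where $\sw=\sw(u)$. For $z\in\R$ and large $N$ we define $s^N(z)$ by
\begin{equation}\label{sN}
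\int_s^{s^N(z)}\varrho(u)\,du=\frac{z}{\cc_1N^{1/3}}.
\end{equation}

\begin{lemma}\label{LemWalk}
Consider free walks with parameters $s^N(z)$, with prescribed first edges whose rescaled positions converge. Their rescalings converge weakly to Brownian motion with diffusion parameter $2$ and drift $-2z$. The convergence holds for the norm $\sup_x|f(x)|/(1+|x|)$. If $z=0$ and the walks are conditioned on a later edge, whose rescaled position converges to a point at a strictly later time, then their rescalings converge to the corresponding Brownian bridge.
\end{lemma}

We now introduce the extra path. For an up-right path $X$, set $W(X)=0$ if $X$ shares an edge with $L_1$ or goes strictly below it. Otherwise set $W(X)=\kappa^j$, where $j$ is the number of vertices common to $X$ and $L_1$. Then
\begin{equation}\label{Wbound}
\mathbf 1\{X>L_1\}\le W(X)\le\mathbf 1\{X\ge L_1\}.
\end{equation}
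For $m,n\ge0$, let $\mathcal P(m,n)$ be the set of paths whose first edge enters $(m,0)$ from the left and whose last edge leaves $(0,n)$ upward. For distinct $s_1,s_2\in(t,\gamma)$ define
\begin{equation}\label{DefG}
G_N=\sum_{m,n\ge0}\sx(s_1)^m\sy(s_2)^n\sum_{X\in\mathcal P(m,n)}\wt(X)\,\E W(X),\qquad F=-\frac{[\gamma+s_1][\gamma+\bar s_2]}{c\,[s_2-s_1]}.
\end{equation}
The next lemma is the only place where the integrability of the model is used.

\begin{lemma}\label{LemExact}
Suppose that $s_1,s_2\to s$ and $N|s_2-s_1|\to\infty$. Then
$$\mathcal R_N:=1-\frac{G_N}F=(1+o(1))\exp\Big(N\int_{s_1}^{s_2}\big(g(\gamma-u)+g(u-t)\big)\,du\Big).$$
\end{lemma}

Lemmas \ref{LemArc}, \ref{LemWalk} and \ref{LemExact} are proved in Section \ref{S5}.

\section{Preliminaries on probes and exchanges}\label{S3}

\subsection{The Rains identity}
Let $B$ be a standard two-sided Brownian motion, and put
$$\CX_{z_1,z_2}(x)=\sqrt2B(x)-2z_1x\,\mathbf 1_{x<0}-2z_2x\,\mathbf 1_{x>0}.$$

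\begin{definition}
A family of \emph{probes} consists of random continuous functions $\CX^N_{z_1,z_2}$, defined for $z_1\ne z_2$ and large $N$, with the following two properties.
\begin{itemize}
\item[(P1)] $\CX^N_{z_1,z_2}\Rightarrow\CX_{z_1,z_2}$ for the norm $\sup_x|f(x)|/(1+|x|)$.
\item[(P2)] Changing $z_2$ changes the law of the restriction to $(-\infty,0]$ by a density that is bounded uniformly in $N$. The same holds for $z_1$ and $[0,\infty)$.
\end{itemize}
Let $f^N:\R\to[-\infty,\infty)$ be random upper semicontinuous functions, independent of the probes, and let $\CM^N=\sup_x(f^N(x)-\CX^N_{z_1,z_2}(x))$. We say that $f^N$ satisfies the \emph{Rains identity} at $(z_1,z_2)$ if
\begin{equation}\label{Rains}
\lim_{N\to\infty}\E\,e^{(z_1-z_2)\CM^N}=e^{(z_1^3-z_2^3)/3}.
\end{equation}
\end{definition}

\begin{lemma}\label{LemRains}
Suppose that $f^N$ satisfies the Rains identity for all $z_1>z_2$.
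\begin{enumerate}
\item For $K\ge1$ and $\epsilon>0$ there is a constant $A$, depending only on $K$ and $\epsilon$, such that $\limsup_N\PP\big(\sup_x(f^N(x)+K|x|)>A\big)\le\epsilon$.
\item If $f^N\Rightarrow f$ uniformly on compact sets along a subsequence, then $f$ satisfies (\ref{Rains0}) with $\CX=\CX_{z_1,z_2}$ for all $z_1>z_2$.
\item Suppose that the identity also holds at $(-1,1)$. Then for $\epsilon>0$ there is $T>0$, depending only on $\epsilon$, such that $\limsup_N\PP\big(\max_{|x|\le T}f^N(x)<-T\big)\le\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $(z_1,z_2)=(K+1,K)$. For $x\ge0$ we have
$$f^N(x)+Kx\le\CM^N+\sup_{y\ge0}\big(\CX^N_{z_1,z_2}(y)+Ky\big).$$
The upper tail of the first term is controlled by (\ref{Rains}) and Markov's inequality. By (P1), the second term converges in law to the supremum of a Brownian motion with drift $-K$. For $x\le0$ we use $(z_1,z_2)=(-K,-K-1)$ in the same way.

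(2) By (1) and (P1), the supremum of $f^N-\CX^N_{z_1,z_2}$ over $|x|\ge T$ tends to $-\infty$ in probability when first $N\to\infty$ and then $T\to\infty$. Hence $\CM^N\Rightarrow\sup(f-\CX_{z_1,z_2})$ along the subsequence. Write $\CM^N=\max(\CM^N_-,\CM^N_+)$, where $\CM^N_\pm$ are the suprema over the two half-lines. Property (P2) and the identity at $(z_1,2z_2-z_1)$ show that $\E e^{2(z_1-z_2)\CM^N_-}$ is bounded. The identity at $(2z_1-z_2,z_2)$ does the same for $\CM^N_+$. The variables in (\ref{Rains}) are therefore uniformly integrable, and we may pass to the limit.

(3) Take $(z_1,z_2)=(-1,1)$. By Markov's inequality, part (1) and (P1), there is $A=A(\epsilon)$ such that for large $N$, with probability at least $1-\epsilon$,
$$\CM^N>-A,\qquad f^N(x)\le A-4|x|\quad\text{and}\quad|\CX^N_{-1,1}(x)|\le A+3|x|\quad\text{for all }x.$$
On this event, a point where $f^N-\CX^N_{-1,1}>-A$ has $|x|\le3A$ and $f^N(x)\ge-11A$. So we can take $T=11A$.
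\end{proof}

\begin{lemma}\label{LemAiry}
The function $f(x)=\CA_1(x)-x^2$ satisfies (\ref{Rains0}) for all $z_1>z_2$.
\end{lemma}

\begin{proof}
We adapt the change of measure from \cite{EJS}. Let $\Gamma(y)$ be the Brownian last passage value across $N$ independent standard Brownian motions from time $y\le N$ to time $N$. Put
$$f^N(x)=N^{-1/3}\big(\Gamma(2N^{2/3}x)-2N+2N^{2/3}x\big),$$
with $f^N(x)=-\infty$ if $2N^{2/3}x>N$. Then $f^N\Rightarrow f$ uniformly on compact sets; see \cite{CH} and \cite[Theorem 2.1]{DOV}.

Let $S$ be an independent two-sided Brownian motion with $S(0)=0$, drift $\nu_1$ on the negative half-line and drift $\nu_2$ on the positive half-line, where $\nu_i=1+z_iN^{-1/3}$. Let $H=\sup_{y\le N}(S(y)+\Gamma(y))$. If $S$ had drift $\nu_1$ everywhere, then $H-S(N)$ would be a sum of $N$ independent exponential variables of rate $\nu_1$, by the Burke theorem for Brownian queues \cite{OY}. Tilting by $e^{(\nu_1-\nu_2)S(N)}$ changes the drift on $[0,N]$ from $\nu_2$ to $\nu_1$. Consequently
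$$\E\,e^{(\nu_1-\nu_2)(H-2N)}=e^{N(\nu_1^2-\nu_2^2)/2-2N(\nu_1-\nu_2)}(\nu_1/\nu_2)^N\ \longrightarrow\ e^{(z_1^3-z_2^3)/3}.$$
Since $N^{-1/3}(H-2N)$ has the law of $\sup(f^N-\CX_{z_1,z_2})$, this is the Rains identity with the probes $\CX^N=\CX$. Now apply Lemma \ref{LemRains}(2).
\end{proof}

\subsection{Probing the top path}

\begin{proposition}\label{PropProbe}
For every $x_0\in\R$, the functions $f^N(x)=\CL^N_1(x_0+x)+2x_0x+x_0^2$ satisfy the Rains identity for all $z_1\ne z_2$, for a suitable family of probes.
\end{proposition}

\begin{proof}
Put $s_i=s^N(x_0+z_i)$, and write $\sx_i,\sy_i,\sw_i$ for the values of (\ref{xyw}) at $s_i$. Let
$$\lambda=\int_{s_1}^{s_2}\varrho(u)\,du=\frac{z_2-z_1}{\cc_1N^{1/3}}.$$

\noindent\textbf{Step 1.} We construct the probes from an infinite measure on paths. For an edge $e$ that \emph{starts} at $(m,n)$, let $V(e)=\sx_2^{-m}\sy_2^n$ if $e$ points up and $V(e)=\sw_2\sx_2^{-m}\sy_2^n$ if it points right. For an edge $e$ that \emph{ends} at $(m,n)$, let $U(e)=\sx_1^m\sy_1^{-n}$ if $e$ points right and $U(e)=\sw_1^{-1}\sx_1^m\sy_1^{-n}$ if it points up. By (\ref{xyw}),
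\begin{equation}\label{Harm}
V(e)=\sum_{e'}\wt(e,e')V(e'),\qquad U(e')=\sum_eU(e)\wt(e,e').
\end{equation}
The numbers $\wt(e,e')V(e')/V(e)$ are the transition probabilities of the free walk with parameter $s_2$. Likewise, $U(e)\wt(e,e')/U(e')$ describes a walk, run backward in time, whose steps form the Markov chain with parameter $s_1$.

Choose an edge $e$ starting at time $0$ with mass $U(e)V(e)$, and continue it in both directions by these two walks. This defines a measure $\MM$ on doubly infinite paths. By (\ref{Harm}), the paths that contain any given consecutive edges $e_0,\dots,e_j$ have mass
\begin{equation}\label{Cyl}
U(e_0)\,\wt(e_0,e_1)\cdots\wt(e_{j-1},e_j)\,V(e_j).
\end{equation}
In particular, by (\ref{logder}), the paths through a vertex $(m,n)$ have mass
\begin{equation}\label{Mass}
\Pi(m,n)=\pi_0\exp\Big(\int_{s_1}^{s_2}\big(m\varphi(u)+n\varphi(\bar u)\big)du\Big),\qquad\pi_0=\frac1{\sw_1\sx_1}+\frac{\sw_2}{\sy_1}.
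\end{equation}
Raising all paths by $2$ in height, which is the shift by $(-1,-1)$, multiplies masses by $e^{-2\lambda}$.

Fix a vertex $(m,n)$ within bounded distance of the point whose rescaled position is $(x_0,-x_0^2)$. Let $X$ be independent of $L_1$, with the law of $\MM$ conditioned to pass through $(m,n)$. We obtain $\CX^N_{z_1,z_2}$ from $X$ in the way that $f^N$ is obtained from $L_1$. Lemma \ref{LemWalk} gives (P1). Property (P2) holds because the two halves of $X$ interact only through the direction of one edge, and the probabilities of all individual steps are bounded below. With $M=\max(L_1-X)\in2\Z$, we have $(z_1-z_2)\CM^N=-\lambda M$.

\medskip
\noindent\textbf{Step 2.} We show that
\begin{equation}\label{Key}
\frac{\Pi(m,n)}{2|\lambda|}\,\E e^{-\lambda M}=(1+o(1))\,|F|\,\mathcal R_N.
\end{equation}
Let $Q$ be the quadrant of vertices with both coordinates nonnegative. It contains $L_1$, and all other vertices lie strictly above $L_1$. Almost every path that meets $Q$ does so along an element of some $\mathcal P(m',n')$. The first edge of that element has $U=\sx_1^{m'}$ and its last edge has $V=\sy_2^{n'}$. Hence, by (\ref{Cyl}), the integral of $\E W$ over the paths that meet $Q$ equals $G_N$. Paths that miss $Q$ have $W=1$.

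Suppose first that $z_1<z_2$, so that $\lambda>0$ and $F<0$. By (\ref{Wbound}), $W(X+2j)$ equals $1$ for $2j>M$, equals $0$ for $2j<M$, and lies in $[0,1]$ for $2j=M$. Since $\lambda\to0$,
$$\int\E W\,d\MM=\Pi(m,n)\,\E\sum_{j\in\Z}e^{-2j\lambda}W(X+2j)=(1+o(1))\frac{\Pi(m,n)}{2\lambda}\E e^{-\lambda M}.$$
A path misses $Q$ exactly when its height at time $0$ is positive. Such paths have mass $\pi_0/(e^{2\lambda}-1)=O(|F|)$. The left side above is therefore $G_N+O(|F|)=|F|(\mathcal R_N+O(1))$. As $g>0$, Lemma \ref{LemExact} gives $\mathcal R_N\to\infty$, and (\ref{Key}) follows.

Now suppose that $z_1>z_2$, so that $\lambda<0$ and $F>0$. Summing over $2j\le M$ instead, we get
$$\int(1-\E W)\,d\MM=(1+o(1))\frac{\Pi(m,n)}{2|\lambda|}\E e^{-\lambda M}.$$
We compute the mass of the paths that meet $Q$ by splitting them into alternating horizontal and vertical runs. By (\ref{xyw}) we have $1-b\sx_1/a=c\sw_1\sx_1/a$ and $1-b\sy_2/a=c\sy_2/(a\sw_2)$. Paths with a single turn in $Q$ thus contribute $a\sw_2/(c\sw_1\sx_1\sy_2)$, and each further pair of turns multiplies this by $\sw_2/\sw_1<1$. The total is
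$$\frac{a}{c\,\sx_1\sy_2(\sw_1/\sw_2-1)}=F,$$
where we used $[s_1-t][\gamma-s_2]-[\gamma-s_1][s_2-t]=-a[s_2-s_1]$. So the integral equals $F-G_N=F\mathcal R_N$, which again gives (\ref{Key}).

\medskip
\noindent\textbf{Step 3.} Both $\pi_0$ and $2|\lambda F|$ converge to $\frac{[\gamma+s]}{[s-t]}+\frac{[\gamma+\bar s]}{[\gamma-s]}$. Combining (\ref{Mass}), (\ref{Key}) and Lemma \ref{LemExact}, we obtain
\begin{equation}\label{Key2}
\E e^{-\lambda M}=(1+o(1))\exp\Big(-N\int_{s_1}^{s_2}D(u;m/N,n/N)\,du\Big).
\end{equation}
The time and height of $(m,n)$ differ from those of $N(\sm,\sn)$ by $\delta\tau=\cc_2N^{2/3}x_0+O(1)$ and $\delta H=p\,\delta\tau-\cc_1N^{1/3}x_0^2+O(1)$. By (\ref{DefD}),
$$ND(u;m/N,n/N)=ND(u;\sm,\sn)-\varrho(u)\big(\delta H-p(u)\delta\tau\big).$$
Substitute $u=s^N(z)$, with $z$ bounded. Since $D(\cdot\,;\sm,\sn)$ has a double zero at $s$, Taylor's formula and (\ref{Consts}) give
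$$ND(u;\sm,\sn)=\varrho\,\cc_1N^{1/3}(z^2+o(1)),\qquad\delta H-p(u)\delta\tau=\cc_1N^{1/3}(2zx_0-x_0^2+o(1)).$$
Also $dz=\cc_1N^{1/3}\varrho(u)\,du$. The exponent in (\ref{Key2}) therefore tends to
\[
-\int_{x_0+z_1}^{x_0+z_2}(z-x_0)^2\,dz=\frac{z_1^3-z_2^3}3.\qedhere
\]
\end{proof}

\subsection{Exchanging a path with a free walk}
Let $Y$ be a free walk with any parameter on a finite time interval $J$, with a prescribed first edge, and independent of the configuration $L$. We set $L_0=\infty$ and fix $k<N$. Let $\tau_1<\tau_2$ be integers in the interior of $J$. We call $(\tau_1,\tau_2)$ \emph{exchangeable} if $Y=L_k$ at both ends, both paths lie in the square during $[\tau_1,\tau_2]$, and throughout the open interval
$$\text{either}\quad L_k<Y<L_{k-1}\qquad\text{or}\qquad L_{k+1}<Y<L_k.$$
Below, the pieces that we exchange are always within distance $O(N^{2/3})$ of $N(\sm,\sn)$. By Lemma \ref{LemArc} they lie in the square when $N$ is large. Note also that the components of $\{Y\ne L_k\}$ begin and end at integer times, because $Y-L_k$ is even at integer times and has slopes $0$ and $\pm2$.

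\begin{lemma}\label{LemSwap}
Let $(L',Y')$ be obtained from $(L,Y)$ by exchanging $L_k$ and $Y$ on an exchangeable interval. Then $L'$ is a configuration, and the probabilities of the two outcomes satisfy $\PP(L,Y)\le C_0\,\PP(L',Y')$, where $C_0=\max(b/c,c/b)^4$.
\end{lemma}

\begin{proof}
Inside the interval, $L_k'$ lies strictly between its neighbors. So $L'$ is a configuration with no more contacts than $L$, and the factor $\kappa^{\#\{\text{contacts}\}}$ in (\ref{Law}) does not decrease. As we saw after (\ref{Harm}), the probability of $Y$ is $\wt(Y)$ times a function of its first and last edges, and these edges are unchanged. Finally, the only factors of $\wt(L_k)\wt(Y)$ that can change are the four at times $\tau_1$ and $\tau_2$.
\end{proof}

\begin{lemma}\label{LemDip}
For every $\epsilon>0$ there is $K>0$ with the following property. Fix $k\in\N$, an affine function $\ell$, and a compact interval $I$ of length $T$. Then for large $N$ each of the following events has probability at most $\epsilon$.
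\begin{enumerate}
\item There are $x_1<x<x_2$ in $I$ such that $\CL^N_k\ge\ell$ at $x_1$ and $x_2$, $\CL^N_{k-1}\ge\ell$ on $[x_1,x_2]$, and $\CL^N_k(x)\le\ell(x)-K\sqrt T$.
\item There are $x_1<x<x_2$ in $I$ such that $\CL^N_k\le\ell$ at $x_1$ and $x_2$, $\CL^N_{k+1}\le\ell$ on $[x_1,x_2]$, and $\CL^N_k(x)\ge\ell(x)+K\sqrt T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1); for (2) all inequalities are reversed. Let $\mathcal Y$ be the rescaling of an independent free walk, defined on a lattice interval that contains $I$ in its interior. By Lemma \ref{LemWalk} we can choose its parameter and starting point so that $\mathcal Y-\ell$ converges on $I$ to a driftless Brownian motion started from $-2\sqrt T$. The event that $-3\sqrt T<\mathcal Y-\ell<-\sqrt T$ on $I$ then has probability at least some absolute constant $c_0>0$ for large $N$.

Let $K>3$, and suppose that both this event and the event in (1) occur. The component of $\{\CL^N_k<\mathcal Y\}$ that contains $x$ lies in $(x_1,x_2)$ and is exchangeable. We perform the exchange. The new walk $\mathcal Y'$ reaches $\ell-K\sqrt T$ inside this component and nowhere else in $I$. The component can thus be recovered from the new pair, so the exchange is injective. By Lemma \ref{LemSwap}, the probability of (1) is at most
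$$c_0^{-1}C_0\,\PP\Big(\min_I(\mathcal Y-\ell)\le-K\sqrt T\Big).$$
The limit of this quantity depends only on $K$ and the weights, and it tends to $0$ as $K\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{ThmMain}}\label{S4}

We deduce the theorem from the next proposition, which is proved in Section \ref{S4.2}.

\begin{proposition}\label{PropMain}
The sequence $\CL^N$ is tight. Every subsequential limit $\CL$ is Brownian Gibbsian, and the family $\{\CL_1(x)+x^2\}_{x\in\R}$ is tight.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $\CL$ be a subsequential limit. By Propositions \ref{PropMain} and \ref{PropAH}, we may write $\CL_k(x)=\CA_k(x)-x^2+2\xi x+\zeta$ with $(\xi,\zeta)$ independent of $\CA$. By Proposition \ref{PropProbe} and Lemma \ref{LemRains}(2), the curve $\CL_1$ satisfies (\ref{Rains0}) for all $z_1>z_2$.

We can also compute the left side of (\ref{Rains0}) by conditioning on $(\xi,\zeta)$. Indeed, $\CX_{z_1,z_2}(x)-2\xi x=\CX_{z_1+\xi,z_2+\xi}(x)$, so Lemma \ref{LemAiry} applies. Comparing the two answers gives
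$$\E\exp\Big((z_1-z_2)\big(\zeta+\xi^2+(z_1+z_2)\xi\big)\Big)=1\qquad\text{for all }z_1>z_2.$$
Fix the sum $z_1+z_2$, and let $Z=\zeta+\xi^2+(z_1+z_2)\xi$. Then $\E e^Z=\E e^{2Z}=1$, so $Z=0$ almost surely. Using two different values of the sum, we conclude that $\xi=\zeta=0$.
\end{proof}

\subsection{Bounds on the curves}

\begin{lemma}\label{LemBounds}
For every $\epsilon>0$ there is $A$ such that
\begin{equation}\label{OnePoint}
\limsup_{N\to\infty}\PP\big(|\CL^N_1(x_0)+x_0^2|>A\big)\le\epsilon\qquad\text{for all }x_0\in\R.
\end{equation}
Moreover, $\max_I|\CL^N_k|$ is tight for every $k$ and every compact interval $I$.
\end{lemma}

\begin{proof}
In this proof, ``likely'' means with probability as close to $1$ as we wish for all large $N$, once the constants are chosen large enough.

\medskip
\noindent\textbf{Step 1.} We prove (\ref{OnePoint}). The upper bound follows from Proposition \ref{PropProbe} and Lemma \ref{LemRains}(1). For the lower bound, take $T$ from Lemma \ref{LemRains}(3) and apply that lemma around $x_0-2T$ and $x_0+2T$. It is likely that there are points $x_1<x_0<x_2$ within distance $3T$ of $x_0$ with $\CL^N_1(x_i)\ge-x_i^2-T$. At both points $\CL^N_1$ lies above the line $\ell(x)=-x_0^2-2x_0(x-x_0)-9T^2-T$. By Lemma \ref{LemDip}(1), it is then likely that $\CL^N_1(x_0)\ge\ell(x_0)-K\sqrt{6T}$. None of the constants depends on $x_0$.

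\medskip
\noindent\textbf{Step 2.} Let $k\ge2$. Consider an interval $[x_0-T,x_0+T]$, and let $\ell$ be the affine function that agrees with $A-x^2$ at its ends. We claim that, if $T$ is large, then for each $x_0$ it is likely that $\CL^N_k>\ell$ somewhere on the interval.

By Step 1, it is likely that $\CL^N_1\le\ell$ at both ends and that $\CL^N_1(x_0)\ge\ell(x_0)+T^2-2A$. Suppose also that $\CL^N_k\le\ell$ on the whole interval. Apply Lemma \ref{LemDip}(2) successively to the curves of index $k-1,\dots,1$, raising the line by $K\sqrt{2T}$ each time. Outside $k-1$ events of small probability, we get $\CL^N_1\le\ell+kK\sqrt{2T}$. This is impossible once $T^2>2A+kK\sqrt{2T}$, which proves the claim.

\medskip
\noindent\textbf{Step 3.} Lemma \ref{LemRains}(1) bounds all curves from above on $I$. We prove the lower bound by induction on $k$. By Step 1 if $k=1$, and by Step 2 otherwise, it is likely that $\CL^N_k$ exceeds a constant at some point on each side of $I$, inside a fixed larger interval. By induction, it is likely that $\CL^N_{k-1}$ exceeds a constant on all of the larger interval. Lemma \ref{LemDip}(1), with a constant function $\ell$, now bounds $\CL^N_k$ from below on $I$.
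\end{proof}

\subsection{Proof of Proposition \ref{PropMain}}\label{S4.2}
The last assertion of the proposition follows from (\ref{OnePoint}). We prove the other two in two steps.

\medskip
\noindent\textbf{Step 1.} We compare the top curves with independent walks. Fix $k\in\N$ and $T,\epsilon>0$. Let $I_j=[-T-k+j,T+k-j]$ for $-1\le j\le k$, so that the intervals decrease to $I_k=[-T,T]$. By Lemma \ref{LemBounds} there is $A$ such that the event
$$\mathsf B=\big\{|\CL^N_j|\le A\text{ on }I_{-1}\text{ for all }j\le k\big\}$$
has probability at least $1-\epsilon$ for large $N$.

For $1\le j\le k$, let $\psi_j$ equal $A+k+1-j$ on $I_j$, equal $-A-1$ outside $I_{j-1}$, and be linear in between. Let $\mathcal Y_1,\dots,\mathcal Y_k$ be the rescalings of independent free walks with parameter $s$, started near height $-A-1$ at the left end of $I_{-1}$. Let $\mathsf T$ be the event that $|\mathcal Y_j-\psi_j|<1/3$ on $I_{-1}$ for all $j$. By Lemma \ref{LemWalk} and the support theorem for Brownian motion, $\PP(\mathsf T)\ge\delta>0$ for large $N$.

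On $\mathsf B\cap\mathsf T$, the component of $\{\mathcal Y_j>\CL^N_j\}$ that contains $0$ includes $I_j$ and lies inside $I_{j-1}$. We exchange the $j$-th curve with the $j$-th walk on this component, in the order $j=1,\dots,k$. Each component is exchangeable when its turn comes. Indeed, for $j\ge2$ the curve of index $j-1$ has by then been replaced on $I_{j-1}$ by $\mathcal Y_{j-1}$, which lies strictly above $\mathcal Y_j$ there.

The resulting map is injective, since each exchange is undone on the component around $0$ of the set where the new curve and the new walk differ. On $[-T,T]$ the new walks coincide with the old curves. Lemma \ref{LemSwap} thus gives, for every measurable $\Phi:C([-T,T])^k\to[0,1]$,
\begin{equation}\label{Density}
\E\,\Phi(\CL^N_1,\dots,\CL^N_k)\le\epsilon+\delta^{-1}C_0^k\,\E\,\Phi(\mathcal Y_1,\dots,\mathcal Y_k).
\end{equation}
Since the walks are tight and $k,T,\epsilon$ are arbitrary, $\CL^N$ is tight.

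Let $\CL$ be a subsequential limit. Inequality (\ref{Density}) passes to the limit for continuous $\Phi$, and then extends to measurable $\Phi$. So on $[-T,T]$ the law of $(\CL_1,\dots,\CL_k)$ is absolutely continuous with respect to that of independent Brownian motions started at an earlier time. The minimum over $[-T,T]$ of the difference of two such motions has no atom at $0$. Since the curves of $\CL$ are weakly ordered, they are almost surely strictly ordered.

\medskip
\noindent\textbf{Step 2.} We pass the Gibbs property to the limit. By Skorohod's theorem we may assume that $\CL^N\to\CL$ almost surely along the subsequence. Fix $k_1\le k_2$ and $x_1<x_2$, and round $x_1,x_2$ to lattice times. Condition on everything except the curves of index $k_1,\dots,k_2$ strictly between these times. By (\ref{Law}), these curves are then independent bridges of the free walk, reweighted by a factor $W_N\in[0,1]$. This factor is $1$ if the bridges and their two neighbors are strictly ordered, and it is $0$ if the order is strictly violated somewhere.

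By Lemma \ref{LemWalk}, the unweighted bridges converge to Brownian bridges with endpoints given by $\CL$. The endpoints are strictly ordered by Step 1. Almost surely, the Brownian bridges and their neighbors are either strictly ordered or strictly violate the order, and the first alternative has positive probability \cite[Lemmas 2.2 and 2.3]{DM}. Hence $W_N$ converges, jointly with the bridges, to the indicator of strict ordering.

It follows that the conditional expectation of any bounded continuous function of these curves converges almost surely to its expectation under the law of avoiding Brownian bridges. Multiply by a bounded continuous function of finitely many values of the ensemble outside $\{k_1,\dots,k_2\}\times[x_1,x_2]$, and take expectations. Bounded convergence and the monotone class theorem, as in \cite[Section 5.2]{DM}, show that $\CL$ is Brownian Gibbsian. \qed

\subsection{Proof of Corollary \ref{Cor}}
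Theorem \ref{ThmMain} gives $N^{-1}L_1(\tau N)\to\sh(\tau)$ in probability for each $\tau\in(\tau_-,\tau_+)$. The paths are $1$-Lipschitz, so the convergence is uniform on $[\tau_-,\tau_+]$. By Lemma \ref{LemArc} we have $\tau_-<0<\tau_+$ and $\sh(\tau_\pm)=-|\tau_\pm|$. The Lipschitz bound and $L_1(\tau)\le-|\tau|$ then give uniform convergence on the rest of $\R$. This proves (1).

The event in (2) is $\{L_1(n_N-m_N)<-m_N-n_N\}$, so its probability tends to $\PP(\CA_1(0)\le r)=F_2(r)$.

In (3) we have $p=0$. Theorem \ref{ThmMain} and Lemma \ref{LemRains}(1) give $\sup_x\CL^N_1(x)\Rightarrow\sup_x(\CA_1(x)-x^2)$. The limit has distribution function $F_1(4^{1/3}r)$ by \cite{J03}. \qed

\section{Appendix}\label{S5}

The three regimes of $\Delta$ are handled together by means of the symmetric measure
$$\mu(dy)=\frac{\sinh((\pi/2-\gamma)y)}{\sinh(\pi y/2)}\,dy,\qquad e^{-|y|}\,dy,\qquad2\sum_{l\in\Z}e^{-2\gamma|l|}\delta_{2l}(dy),$$
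for $|\Delta|<1$, $\Delta=-1$ and $\Delta<-1$ respectively; see \cite{ZJ}. It satisfies
\begin{equation}\label{Laplace}
\varphi(u)=\int e^{uy}\mu(dy)\quad(|u|<\gamma),\qquad\quad g(u)=\frac12\int\frac{\sinh uy}{\sinh\gamma y}\,\mu(dy)\quad(|u|<2\gamma).
\end{equation}
For $\Delta\ge-1$, both formulas follow from $\int_0^\infty\frac{\sinh((\beta-u)y)}{\sinh\beta y}dy=\frac\pi{2\beta}\cot\frac{\pi u}{2\beta}$ and its limit as $\beta\to\infty$. For $\Delta<-1$, they follow by summing geometric series and using the product formula
\begin{equation}\label{Product}
\vartheta(u)=Ce^{-u^2/2\gamma}\sinh u\prod_{j\ge1}(1-e^{2u-4j\gamma})(1-e^{-2u-4j\gamma}),
\end{equation}
which comes from Jacobi's imaginary transformation.

\subsection{Proof of Lemma \ref{LemArc}}
By (\ref{Laplace}), $g>0$ on $(0,2\gamma)$, and $\log\varphi$ is even and strictly convex. Since $s+\bar s>0$,
\begin{equation}\label{Wronsk}
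\frac d{ds}\log\frac{\varphi(s)}{\varphi(\bar s)}=(\log\varphi)'(s)-(\log\varphi)'(-\bar s)>0.
\end{equation}
Hence $p'<0$, and the linear system $D=\partial_sD=0$ has a unique solution $(\sm,\sn)$.

Put $\beta=(\gamma+t)/2\in(0,\gamma)$. By (\ref{Laplace}) and the symmetry of $\mu$, for $u\in(t,\gamma)$ we have
$$D(u;\sm,\sn)=\int e^{(u-\beta)y}E(y)\,\mu(dy),\qquad E(y)=\sm e^{\beta y}+\sn e^{-\beta y}-k(y),\qquad k(y)=\frac{\sinh((\gamma-\beta)y)}{\sinh\gamma y}.$$
The defining equations say that $E$ is orthogonal to all affine functions with respect to the measure $\nu=e^{(s-\beta)y}\mu$, which has infinite support. So $E$ changes sign at least twice.

The function $k$ is strictly log-concave, because $v\mapsto v/\sinh v$ decreases on $(0,\infty)$. As $k(y)e^{-\beta y}\to1$ when $y\to-\infty$, it follows that $k(y)e^{-\beta y}$ is strictly decreasing and less than $1$. If $\sn\le0$, then $E(y)e^{-\beta y}$ would be strictly increasing, which is impossible. Thus $\sn>0$, and by symmetry $\sm>0$. At a point where $E<0$ we get $\sm<k(y)e^{-\beta y}<1$, and likewise $\sn<1$.

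Now $\log(\sm e^{\beta y}+\sn e^{-\beta y})-\log k(y)$ is strictly convex. Hence $E$ is negative on an interval $(y_1,y_2)$ and positive outside its closure. By orthogonality,
$$\partial_s^2D=\int y^2E\,d\nu=\int(y-y_1)(y-y_2)E\,d\nu>0.$$
Differentiating the defining equations gives
$$\sm'\varphi(s)+\sn'\varphi(\bar s)=0,\qquad\sm'\varphi'(s)-\sn'\varphi'(\bar s)=-\partial_s^2D.$$
Together with (\ref{Wronsk}), these show that $\sm'<0<\sn'$ and that the slope $-(\sm'+\sn')/(\sn'-\sm')$ equals $p$. Finally, $\sm\varphi(s)+\sn\varphi(\bar s)=g(\gamma-s)+g(s-t)$ is bounded, while $\varphi(\gamma-)=\infty$. Therefore $\sm(\gamma-)=\sn(t+)=0$. \qed

\subsection{Proof of Lemma \ref{LemWalk}}
Let $\eta=\frac12\log(\sx(u)/\sy(u))$. By (\ref{xyw}), the matrix
$$\frac1a\begin{pmatrix}be^\eta&ce^{-\eta}\\ce^\eta&be^{-\eta}\end{pmatrix}$$
has the positive eigenvector $(1/\sx,\sw/\sy)$ with eigenvalue $(\sx\sy)^{-1/2}$. The steps of the free walk form the associated Markov chain. The asymptotic mean and variance of a height increment are therefore the first two derivatives of $-\frac12\log(\sx\sy)$ with respect to $\eta$. By (\ref{logder}) we have $d\eta/du=-\varrho(u)$, and these derivatives equal $p(u)$ and $\sigma^2(u)$. For $u=s^N(z)$, the rescaled variance tends to $\sigma^2\cc_2/\cc_1^2=2$, and the rescaled drift tends to $-z\sigma^2\cc_2/\cc_1^2=-2z$.

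The centered walk is within a bounded distance of a martingale with bounded increments. The martingale functional central limit theorem gives convergence on compact sets, and Doob's inequality on dyadic intervals upgrades it to the weighted norm. For bridges, we use the local limit theorem for finite Markov chains \cite{Kol}. On any proper initial fraction of the time interval, the density of the bridge with respect to the walk is bounded and converges to the corresponding Brownian density. The same holds for the time reversal, which gives convergence on the whole interval. \qed

\subsection{Proof of Lemma \ref{LemExact}}
For $|v|<\gamma$, let $P_k(y;v)$ be the monic orthogonal polynomials for the measure $e^{vy}\mu(dy)$. Let $h_k(v)$ be their squared norms, and let $R_k=h_k/h_{k-1}$. With $\omega=\gamma+v$, define
$$R^\circ_k(v)=\frac{k^2}{\vartheta(\omega)^2}\,\frac{\Theta((k+1)\omega)\,\Theta((k-1)\omega)}{\Theta(k\omega)^2}.$$
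We rely on the known asymptotics of these polynomials. Locally uniformly in $v\in(-\gamma,\gamma)$, the quantity $R_k/R_k^\circ-1$ is $O(k^{-1-\epsilon})$ for some $\epsilon>0$ if $|\Delta|<1$ (Bleher and Fokin \cite{BF}), is $O(k^{-1}\log^{-2}k)$ if $\Delta=-1$ (Bleher and Bothner \cite{BB}), and is $O(k^{-2})$ if $\Delta<-1$ (Bleher and Liechty \cite{BL}, whose variable is $y/2$). We need only the consequence
\begin{equation}\label{Summable}
\sum_{k\ge1}\sup_{v\in I}\big|\log(R_k(v)/R^\circ_k(v))\big|<\infty\qquad\text{for every compact }I\subset(-\gamma,\gamma).
\end{equation}
Put $\theta=s_2-s_1$ and
$$\Psi_k(v,u)=\int P_k(y;v)e^{uy}\mu(dy),\qquad T_k(u,u')=\frac{\Psi_k(t,u)\Psi_k(t,u')}{h_k(t)}.$$

\noindent\textbf{Step 1.} We prove the exact formula
\begin{equation}\label{Exact}
\mathcal R_N=\Big(\frac{\sw(s_2)}{\sw(s_1)}\Big)^N\Big(1-\frac1{\varphi(\gamma-\theta)}\sum_{k<N}T_k(s_1,\bar s_2)\Big).
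\end{equation}
Suppose that the vertex in column $i$ and row $j$ has the weights $[\gamma-t_{ij}]$, $[\gamma+t_{ij}]$, $[2\gamma]$, where $t_{ij}=u_i+v_j$. The Izergin--Korepin formula \cite{ICK} states that the domain wall partition function is
$$\frac{\prod_{i,j}[\gamma-t_{ij}][\gamma+t_{ij}]}{\prod_{i<j}[u_j-u_i][v_j-v_i]}\,\det\big(\varphi(t_{ij})\big).$$
This is an algebraic identity, so the weights need not be positive.

Let $Z_N$ be the partition function of our model, which is the limit $u_i\to t$, $v_j\to0$. Add a column on the left with parameter $s_1$ and a row on top with parameter $\bar s_2-t$, and call the new partition function $Z'$. The new corner has $t_{ij}=\gamma-\theta$. The ratio of the two determinants is a Schur complement. In the limit, the old block becomes the moment matrix of $e^{ty}\mu(dy)$, and the new column and row become the moment vectors of $e^{s_1y}\mu(dy)$ and $e^{\bar s_2y}\mu(dy)$. Passing from monomials to the $P_k$, we find
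$$\frac{Z'}{Z_N}=\Big(\frac{[\gamma-s_1][\gamma+s_1][\gamma-\bar s_2][\gamma+\bar s_2]}{[s_1-t][\bar s_2-t]}\Big)^N\frac c{\varphi(\gamma-\theta)}\Big(\varphi(\gamma-\theta)-\sum_{k<N}T_k(s_1,\bar s_2)\Big).$$

On the other hand, a configuration of the larger square is a configuration of the old square together with one new top path. If this path runs through the new corner, the new vertices contribute $c\,([\gamma+s_1][\gamma+\bar s_2])^N$. Otherwise it crosses the old square along some $X\in\mathcal P(m,n)$ with $m,n<N$. In that case the new corner contributes $[\theta]$, the new column contributes $c[\gamma+s_1]^{N-1}\sx(s_1)^m$, and the new row contributes $c[\gamma+\bar s_2]^{N-1}\sy(s_2)^n$. The weight of the old square is multiplied by $\wt(X)W(X)$. Since $W(X)=0$ when $m\ge N$ or $n\ge N$, we get
$$\frac{Z'}{Z_N}=c\,\big([\gamma+s_1][\gamma+\bar s_2]\big)^N\Big(1-\frac{G_N}F\Big).$$
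Comparing the two expressions and using $\sw(\bar s_2)=1/\sw(s_2)$ gives (\ref{Exact}).

\medskip
\noindent\textbf{Step 2.} We write $\Psi_k$ as an iterated integral. Differentiating the orthogonality relations gives $\partial_vP_k=-R_kP_{k-1}$. Also $\Psi_0=\varphi(u)$, and $\Psi_k(u,u)=0$ for $k\ge1$. Hence, for $v<u$,
$$\Psi_k(v,u)=\varphi(u)I_k(v,u),\qquad I_k(v,u)=\int_{v<v_k<\dots<v_1<u}\ \prod_{j=1}^kR_j(v_j)\,dv_j.$$
Let $I^\circ_k$ be the same integral with $R^\circ_j$ in place of $R_j$. We claim that
\begin{equation}\label{Icirc}
I^\circ_k(v,u)=k!\Big(\frac{\vartheta(u-v)}{\vartheta(\gamma+u)\vartheta(\omega)}\Big)^k\,\frac{\Theta(k\omega+\gamma+u)\,\Theta(0)}{\Theta(k\omega)\,\Theta(\gamma+u)},\qquad\omega=\gamma+v.
\end{equation}
The right side equals $1$ for $k=0$, and it vanishes at $v=u$ for $k\ge1$. The recursion $\partial_vI^\circ_k=-R^\circ_kI^\circ_{k-1}$ reduces to
$$\frac{\vartheta'}\vartheta(\omega)+\frac{\vartheta'}\vartheta(d)+\frac{\Theta'}\Theta(x)-\frac{\Theta'}\Theta(x+\omega+d)=\frac{\vartheta(\omega+d)\,\Theta(x+\omega)\,\Theta(x+d)}{\vartheta(\omega)\vartheta(d)\,\Theta(x)\,\Theta(x+\omega+d)},$$
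with $d=u-v$ and $x=k\omega$. For $\Delta\ge-1$, this is the formula for a sum of two cotangents. For $\Delta<-1$, both sides are elliptic in $x$ and have the same simple poles and residues. They also both vanish where $\Theta(x+\omega)=0$, so they agree. This proves (\ref{Icirc}).

\medskip
\noindent\textbf{Step 3.} We find the asymptotics of $T_k$. Let $r(u)=\vartheta(u-t)/\vartheta(\gamma+u)$. Then $r(\bar u)=1/r(u)$. Moreover $r'>0$ on $(t,\gamma)$, because $\log\vartheta$ is strictly concave on $(0,2\gamma)$; for $\Delta<-1$ this is visible in (\ref{Product}).

The ratio $I_k(t,u)/I^\circ_k(t,u)$ is the expectation of $\prod_{j\le k}(R_j/R^\circ_j)(v_j)$, when $(v_1,\dots,v_k)$ has density proportional to $\prod_jR^\circ_j(v_j)$. Fix $j$ and a small $\delta>0$. For $t\le v_j\le u-2\delta$ we have $I^\circ_{j-1}(v_j,u)\le C\,I^\circ_{j-1}(v_j,u-\delta)$, since the left side is bounded above and the right side is bounded below. Therefore, by (\ref{Icirc}), the probability that $v_j\le u-2\delta$ is at most
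$$C\,\frac{I^\circ_k(t,u-\delta)}{I^\circ_k(t,u)}\le C'\Big(\frac{r(u-\delta)}{r(u)}\Big)^k.$$
So each $v_j$ tends to $u$ in probability as $k\to\infty$. By (\ref{Summable}), the ratio $I_k(t,u)/I^\circ_k(t,u)$ converges to the positive continuous function $\prod_{j\ge1}(R_j/R^\circ_j)(u)$, locally uniformly in $u\in(t,\gamma)$.

From now on let $\omega=\gamma+t$. By (\ref{Summable}) we also have $h_k(t)\sim C\,k!^2\,\vartheta(\omega)^{-2k}\,\Theta((k+1)\omega)/\Theta(k\omega)$. Altogether, locally uniformly on $(t,\gamma)^2$,
\begin{equation}\label{Tk}
T_k(u,u')=(1+o(1))\,\Omega(k\omega;u,u')\,\big(r(u)r(u')\big)^k\qquad\text{as }k\to\infty,
\end{equation}
where $\Omega$ is positive, continuous, and periodic in its first argument.

\medskip
\noindent\textbf{Step 4.} We show that
\begin{equation}\label{Parseval}
\sum_{k\ge0}T_k(u,u')=\varphi(u+u'-t)\qquad\text{if }u,u'\in(t,\gamma)\text{ and }u+u'<\gamma+t.
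\end{equation}
In this region $r(u)r(u')<1$. By the Christoffel--Darboux formula and Step 3,
$$(\partial_u-\partial_{u'})\sum_{k<n}T_k=\frac{\Psi_n(t,u)\Psi_{n-1}(t,u')-\Psi_{n-1}(t,u)\Psi_n(t,u')}{h_{n-1}(t)}=O\big(n\,(r(u)r(u'))^n\big),$$
locally uniformly. So the series depends only on $u+u'$. For $u=u'$, formula (\ref{Parseval}) is Parseval's identity for the function $e^{(u-t)y}$ in $L^2(e^{ty}\mu)$. Polynomials are dense in this space because the measure has exponential tails.

\medskip
\noindent\textbf{Step 5.} Let $q=r(s_1)r(\bar s_2)=r(s_1)/r(s_2)$, so that $1-q\sim\theta\,(\log r)'(s)$. The averages of $\Omega(k\omega;s,s)$ over $J$ consecutive integers $k$ converge to a constant $\bar\Omega>0$ as $J\to\infty$, uniformly in the position of the block. Indeed, this holds for trigonometric polynomials, and hence for all continuous periodic functions. Since $q\to1$, the factor $q^k$ is asymptotically constant on blocks of fixed length, and any bounded number of terms is negligible. Thus (\ref{Tk}) gives, for $T_k=T_k(s_1,\bar s_2)$,
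$$\sum_{k\ge0}T_k\sim\frac{\bar\Omega}{1-q}\quad\text{and}\quad\sum_{k\ge N}T_k\sim\frac{\bar\Omega\,q^N}{1-q}\quad\text{if }\theta>0,\qquad\quad\sum_{k<N}T_k\sim\frac{\bar\Omega\,q^N}{q-1}\quad\text{if }\theta<0.$$
In the last relation we used $q^N\to\infty$. Compare the first relation, for any sequence with $\theta\downarrow0$, with (\ref{Parseval}) and $\varphi(\gamma-\theta)\sim1/\theta$. This shows that $\bar\Omega=(\log r)'(s)$.

For either sign of $\theta$, the last factor in (\ref{Exact}) is therefore $(1+o(1))q^N$. Finally, since $\vartheta(\gamma+u)=\vartheta(\gamma-u)$,
$$\frac d{du}\log\frac{\sw(u)}{r(u)}=g(u-t)+g(\gamma-u).$$
Integrating from $s_1$ to $s_2$ completes the proof. \qed

\end{document}
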